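\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title[The Andrews-Curtis conjecture for homotopy circles]{A counterexample to the unstable Andrews-Curtis conjecture for homotopy circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a presentation $\langle t,x,y \mid r_1,r_2\rangle$ of $\Z$ which is not $Q^*$-equivalent to $\langle t,x,y\mid x,y\rangle$, and infinitely many $Q^*$-classes of presentations of $\Z$ with two generators and two relators. We deduce that, for balanced presentations of the trivial group, no function of the number of moves needed with stabilization bounds the number needed without it.
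\end{abstract}

\maketitle

Let $\langle x_1,\ldots,x_n \mid r_1,\ldots,r_m\rangle$ be a finite presentation and let $F$ be the free group on its generators. Each of the following operations produces a presentation of the same group.

\noindent (i) Multiply one relator on the right by another.

\noindent (ii) Invert a relator.

\noindent (iii) Conjugate a relator by an element of $F$.

\noindent (iv) Apply one automorphism of $F$ to all the relators.

\noindent (v) Introduce a new generator $z$ together with the relator $z$.

\noindent (vi) Undo (v).

The first three operations are the $Q$-transformations. Allowing (iv) as well gives the $Q^*$-transformations, and allowing all six gives the $Q^{**}$-transformations. Each family generates an equivalence relation with the same name. The Andrews-Curtis conjecture \cite{AC} predicts that a presentation $\langle x_1,\ldots,x_n\mid r_1,\ldots,r_n\rangle$ of the trivial group is $Q$-equivalent to $\langle x_1,\ldots,x_n\mid x_1,\ldots,x_n\rangle$. The stable version asks only for a $Q^{**}$-equivalence. The generalized version \cite{HM} asks for a $Q^{**}$-equivalence between any two presentations whose standard complexes have the same simple homotopy type.

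Adding one generator and no relator to the Andrews-Curtis conjecture gives the following question. Suppose that $\langle t,x_1,\ldots,x_n\mid r_1,\ldots,r_n\rangle$ presents $\Z$, so that its standard complex is a homotopy circle. Must it be $Q^*$-equivalent to $\langle t,x_1,\ldots,x_n\mid x_1,\ldots,x_n\rangle$? For $n=1$ it must, by a theorem of Magnus. We prove that for $n=2$ the answer is no (Theorem \ref{main}). We also find infinitely many $Q^*$-classes of presentations of $\Z$ with two generators and two relators. The three conjectures themselves are not decided here, and our examples become standard once a single generator is added. For the trivial group they show that a short stable trivialization gives no bound on the length of an unstable one (Corollary \ref{trivial}).

The proof has two ingredients. One is the theory of one-relator products of locally indicable groups, due to Brodskii and Howie. The other is a new invariant of presentations with two relators, built from a half of the infinite cyclic cover. It records the stages by which the relators kill the fundamental group of that cover.

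The closest earlier result is due to Barmak \cite{Bar}. He found a presentation of $\Z\times\Z$ with the simple homotopy type of $\langle x,y\mid [x,y],1\rangle$ which is not $Q^*$-equivalent to it. Fern\'andez \cite{Fer} later showed that the two are $Q^{**}$-equivalent. Barmak's obstruction lives in the free metabelian group and comes from a non-elementary matrix over $\Z[X^{\pm1},Y^{\pm1}]$ \cite{BM,Eva}. A similar argument appears in \cite{MMS}. Our two-generator examples are modelled on his, but no solvable quotient detects them. Older examples of inequivalent presentations of torus knot groups \cite{MP,Zie} rest on generating systems which are not Nielsen equivalent, and these do not exist in $\Z$. For the trivial group, the limitations of solvable and finite test groups are described in \cite{HM2,BLM}. Bridson \cite{Bri} and Lishak \cite{Lis} gave very large lower bounds on the number of moves, and Lackenby \cite{Lac} proved the Andrews-Curtis conjecture for thickenable presentations.

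We write $[u,v]=uvu^{-1}v^{-1}$, and $\nc{S}$ for the normal closure of $S$. Two elementary facts will be used throughout. First, $Q$-transformations preserve the normal closure of the relators. They can permute the relators, and they can replace one of them by any word congruent to it modulo the others. Second, automorphisms can be postponed: if $k$ $Q^*$-transformations take $\P$ to $\P'$, then at most $k$ $Q$-transformations take $\P$ to $\phi\P'$ for some automorphism $\phi$.

A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. Such groups are torsion-free. The class contains the free groups and is closed under subgroups, arbitrary direct products and free products.

\begin{theorem}[Brodskii, Howie]\label{BH}
Let $A$ be a free group and $B$ a locally indicable group. Suppose that $\rho\in A*B$ is not a proper power and is not conjugate to an element of $B$. Then $(A*B)/\nc{\rho}$ is locally indicable, and $B$ embeds in it.
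\end{theorem}

If $\rho$ is not conjugate into $A$, this is \cite[Theorem 4.3]{How1} together with \cite[Theorem 4.2]{How2}. Otherwise it reduces to the local indicability of torsion-free one-relator groups \cite{Bro,How2}.

From now on $\X$ is a finite set, $F$ is the free group on $\{t\}\cup\X$, and $N$ is the normal closure of $\X$ in $F$. The group $N$ is free on the elements $x_i=t^ixt^{-i}$ with $x\in\X$ and $i\in\Z$. Let $\sigma$ be conjugation by $t$, so that $\sigma(x_i)=x_{i+1}$. Let $H$ be the subgroup generated by the $x_i$ with $i\geq0$, and let $A$ be the subgroup generated by $\X$. Then
$$H=A*\sigma(H).$$
Normal closures of subsets of $H$ are taken in $H$ unless another group is indicated.

\begin{definition}
A normal subgroup $L$ of $H$ is \emph{closed} if $H/L$ is locally indicable. Intersections of closed subgroups are closed, so every subset $S\subseteq H$ lies in a smallest closed subgroup $\cl(S)$. For $L$ closed, put
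$$\partial L=\{h\in H : \sigma(h)\in L\}.$$
This subgroup is closed, because $\sigma$ embeds $H/\partial L$ in $H/L$. We call $L$ \emph{principal} if $L=\nc{\sigma(\partial L),\rho}$ for some $\rho\in H$. The \emph{defect} $\Delta(L)$ is the set of those terms of the sequence $L,\partial L,\partial^2L,\ldots$ which are not principal.
\end{definition}

Note that $\sigma(\partial L)=L\cap\sigma(H)$. So $H/\partial L$ is a copy of the subgroup of $H/L$ generated by the $x_i$ with $i\geq1$. To say that $L$ is principal is to say that $H/L$ is obtained from this subgroup by adjoining the generators $\X$ and at most one relation.

\begin{lemma}\label{step}
Let $M$ be closed, let $\rho\in H$, and put $L=\cl(\sigma(M),\rho)$. Then $L$ is principal, and one of the following holds:

(a) $\partial L=M$.

(b) $L=\nc{\sigma(\partial L)}$, and $\partial L=\cl(M,\rho')$ for some $\rho'\in H$.
\end{lemma}

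\begin{proof}
We have $H/\nc{\sigma(M)}=A*B$, where $B=\sigma(H)/\sigma(M)$ is locally indicable. Let $\bar\rho$ be the image of $\rho$ in $A*B$.

Suppose first that $\bar\rho$ is not conjugate into $B$. Then it is a power of an element $\bar\rho_0$ which is neither a proper power nor conjugate into $B$. Since $H/L$ is torsion-free, $\bar\rho_0$ is trivial in $H/L$. By Theorem \ref{BH} the group $(A*B)/\nc{\bar\rho_0}$ is locally indicable, so it is equal to $H/L$. By the same theorem $B$ embeds in it, which means that $\partial L=M$. Hence $L=\nc{\sigma(\partial L),\rho_0}$ for any lift $\rho_0$ of $\bar\rho_0$.

Suppose now that $\bar\rho$ is conjugate to the image of $\sigma(\rho')$ for some $\rho'\in H$. Put $M'=\cl(M,\rho')$. The closed subgroup $\partial L$ contains $M$ and $\rho'$, so it contains $M'$. Thus $\nc{\sigma(M')}\subseteq L$. On the other hand, $\nc{\sigma(M')}$ contains $\sigma(M)$ and $\rho$, and it is closed because its quotient is $A*(\sigma(H)/\sigma(M'))$. Therefore $L=\nc{\sigma(M')}$, and the free product decomposition gives $\partial L=M'$. This is (b), and $L$ is principal with trivial extra relator.
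\end{proof}

Call an ordered pair $(L,M)$ of closed subgroups \emph{linked} if there are $\rho,\alpha\in H$ such that
$$L=\cl(\sigma(M),\rho)\qquad\text{and}\qquad M=\cl(L,\alpha).$$

\begin{lemma}\label{linked}
If $(L,M)$ is linked, then $\Delta(L)=\Delta(M)$.
\end{lemma}

\begin{proof}
By Lemma \ref{step}, $L$ is principal. In case (a) of that lemma $\partial L=M$. In case (b) we have
$$M=\cl(\sigma(\partial L),\alpha)\qquad\text{and}\qquad\partial L=\cl(M,\rho'),$$
so $(M,\partial L)$ is linked.

Now put $L_0=L$, $L_1=M$ and $L_{k+2}=\partial L_k$. We have just shown that if $(L_k,L_{k+1})$ is linked, then $L_k$ is principal, and either $L_{k+2}=L_{k+1}$ or $(L_{k+1},L_{k+2})$ is linked. If the equality never occurs, every $L_k$ is principal and both defects are empty. If it occurs for the first time at $k$, then $L_0,\ldots,L_k$ are principal, and the sequences $L_{k+1},L_{k+3},\ldots$ and $L_{k+2},L_{k+4},\ldots$ coincide. In that case too, the terms of even index and the terms of odd index include the same non-principal subgroups.
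\end{proof}

For $r_1,r_2\in H$ define
$$L(r_1,r_2)=\cl\big(\sigma^i(r_1),\sigma^i(r_2) : i\geq0\big).$$
Every element of $N$ is carried into $H$ by all sufficiently high powers of $\sigma$.

\begin{proposition}\label{invariant}
Let $\P=\langle t,\X\mid r_1,r_2\rangle$ with $r_1,r_2\in N$, and choose integers $p,q$ such that $\sigma^p(r_1),\sigma^q(r_2)\in H$. The set
$$\Delta(\P)=\Delta\big(L(\sigma^p(r_1),\sigma^q(r_2))\big)$$
does not depend on $p$ and $q$, and it is invariant under $Q$-transformations.
\end{proposition}

\begin{proof}
Let $u,v\in H$, and put $M=L(u,v)$ and $L=L(u,\sigma(v))$. The closed subgroup $\partial L$ contains all the $\sigma^i(u)$ and $\sigma^i(v)$ with $i\geq0$, so $\sigma(M)\subseteq L$. It follows that $L=\cl(\sigma(M),u)$, and clearly $M=\cl(L,v)$. By Lemma \ref{linked}, $\Delta(L)=\Delta(M)$. The same holds with the roles of $u$ and $v$ exchanged. This proves the independence of $p$ and $q$, and with it the invariance under conjugation of a relator by $t^{\pm1}$.

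It remains to consider (i), (ii) and conjugation by an element $h\in N$. Take $p=q$ so large that $\sigma^p$ carries $r_1$, $r_2$ and $h$ into $H$. Then none of these operations changes $L(\sigma^p(r_1),\sigma^p(r_2))$.
\end{proof}

\bigskip

\noindent Put $\omega=yx^2y^{-1}x^{-3}$ and $w=yt^{-1}\omega t$, and let
$$\P=\langle t,x,y\mid yw^2y^{-1}w^{-3},\ x^{-1}w^4\rangle.$$
For $n\geq2$ let
$$\Q_n=\langle t,x\mid x_2^{-1}[x_0,x_1]^n,\ [x_1,[x_0,x_1]]\rangle,\qquad\text{where } x_i=t^ixt^{-i}.$$

\bigskip

\begin{theorem}\label{main}
(a) The presentation $\P$ is not $Q^*$-equivalent to $\langle t,x,y\mid x,y\rangle$.

(b) No $\Q_n$ is $Q^*$-equivalent to $\langle t,x\mid x,1\rangle$, and the $\Q_n$ lie in infinitely many $Q^*$-classes.

(c) Both $\P$ and the $\Q_n$ are $Q^{**}$-equivalent to these standard presentations, by transformations which use only one additional generator. In particular they present $\Z$, the standard complex of $\P$ is simple homotopy equivalent to $S^1$, and that of $\Q_n$ is simple homotopy equivalent to $S^1\vee S^2$.
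\end{theorem}

Part (c) is a direct computation, which we leave for the end. We treat $Q$-equivalence first and automorphisms afterwards. For each of the two standard presentations $L(r_1,r_2)=H$, and $\partial H=H$. So their defects contain no subgroup other than $H$. By Proposition \ref{invariant}, to rule out a $Q$-equivalence it suffices to find a proper subgroup of $H$ in the defect.

We start with $\Q_n$, where $\X=\{x\}$. Write $c_i=[x_i,x_{i+1}]$, and let $K_n$ be the normal closure in $H$ of the elements $\sigma^i(r_1),\sigma^i(r_2)$ with $i\geq0$. The defining relations of $H/K_n$ are
$$x_{i+2}=c_i^n,\qquad [x_{i+1},c_i]=1\qquad(i\geq0).$$
They imply $c_{i+1}=1$, and hence $x_{i+3}=1$, for every $i\geq0$. Conversely, suppose that $x_j=1$ for $j\geq3$ and that the two relations with $i=0$ hold. Then $c_j=1$ for $j\geq1$, and all the relations hold. Eliminating $x_2$, we get
$$H/K_n=\langle x_0,x_1\mid [x_1,c_0]\rangle.$$

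Let $E$ be the free group on $x_0,x_1$. We use Barmak's winding invariant \cite{Bar}. It is a homomorphism $\lambda\colon[E,E]\to\Z[X^{\pm1},Y^{\pm1}]$ with $\lambda(c_0)=1$, under which conjugation by $x_0$ and $x_1$ becomes multiplication by $X$ and $Y$. Thus $\lambda$ maps the normal closure in $E$ of a subset of $[E,E]$ onto the ideal generated by the image of that subset. Since $\lambda([x_1,c_0])=Y-1$ is not divisible by any integer greater than $1$, and $E/[E,E]$ is torsion-free, $[x_1,c_0]$ is not a proper power. By Theorem \ref{BH}, $H/K_n$ is locally indicable. Therefore $L(r_1,r_2)=K_n$.

Let $\pi\colon H\to E$ be the retraction which kills the $x_i$ with $i\geq2$. Then $\pi(K_n)$ is the normal closure in $E$ of $c_0^n$ and $[x_1,c_0]$, so
\begin{equation}\label{ideal}
\lambda\pi(K_n)=(n,\,Y-1).
\end{equation}
Moreover
$$\pi(\sigma(\partial K_n))=\pi(K_n\cap\sigma(H))\subseteq[E,E]\cap\langle x_1\rangle=1.$$
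If $K_n$ were principal, $\pi(K_n)$ would be the normal closure of one element, and the ideal \eqref{ideal} would be principal. It is not, because it is a proper ideal generated by two coprime elements of a unique factorization domain. Hence $K_n\in\Delta(\Q_n)$. As $K_n\neq H$, the presentation $\Q_n$ is not $Q$-equivalent to $\langle t,x\mid x,1\rangle$.

If $\Q_n$ and $\Q_m$ are $Q$-equivalent, then $K_n=\partial^kK_m$ for some $k\geq0$. For $k\geq1$ the subgroup $\partial^kK_m$ contains $c_0$, whereas $c_0\notin K_n$ by \eqref{ideal}. So $k=0$, and \eqref{ideal} gives $n=m$. Thus the $\Q_n$ are pairwise not $Q$-equivalent.

We turn to $\P$, where $\X=\{x,y\}$. Consider the Baumslag-Solitar group
$$\Gamma=\langle a,b\mid ba^2b^{-1}=a^3\rangle.$$
It is locally indicable by Theorem \ref{BH}, and $a$ has infinite order in it. We need the following observation of G. Higman (see \cite{BS}), whose proof we recall after using it.

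\begin{lemma}[Higman]\label{higman}
The kernel of the homomorphism $F(x,y)\to\Gamma$ given by $x\mapsto a^4$, $y\mapsto b$ is not the normal closure of a single element.
\end{lemma}

Put $\omega_i=\sigma^i(\omega)$ and $w_i=\sigma^{i+1}(w)=y_{i+1}\omega_i$. The elements $\sigma(r_1)$ and $\sigma(r_2)$ lie in $H$. Let $K$ be the normal closure of their images under the nonnegative powers of $\sigma$. The defining relations of $H/K$ are
$$y_{i+1}w_i^2y_{i+1}^{-1}=w_i^3,\qquad x_{i+1}=w_i^4\qquad(i\geq0).$$
The two relations with index $i$ imply
$$\omega_{i+1}=y_{i+1}w_i^8y_{i+1}^{-1}w_i^{-12}=1.$$
For $i\geq1$ we therefore have $w_i=y_{i+1}$, and the relations with index $i$ become $y_{i+1}=1$ and $x_{i+1}=1$. Conversely, suppose that $x_j=y_j=1$ for $j\geq2$ and that the relations with $i=0$ hold. Then $w_i=1$ for $i\geq1$, and all the relations hold. Writing $a=w_0$ and $b=y_1$, and eliminating $x_1=a^4$, we obtain
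$$H/K=\big(F(x_0,y_0)*\Gamma\big)/\nc{\omega_0\,a^{-1}b}.$$
The relator has length two in the free product, so it is not a proper power and is not conjugate into $\Gamma$. By Theorem \ref{BH}, $H/K$ is locally indicable and $\Gamma$ embeds in it. Hence $K=L(\sigma(r_1),\sigma(r_2))$, and $\partial K$ is the kernel of the homomorphism
$$H\to\Gamma,\qquad x_0\mapsto a^4,\quad y_0\mapsto b,\quad x_i,y_i\mapsto1\ \ (i\geq1).$$
In particular $\partial K\neq H$ and $\partial^2K=H$. If $\partial K$ were principal, it would be the normal closure of $\sigma(H)$ and one further element, contrary to Lemma \ref{higman}. So $\partial K\in\Delta(\P)$, and $\P$ is not $Q$-equivalent to $\langle t,x,y\mid x,y\rangle$.

\bigskip

\noindent\textit{Proof of Lemma \ref{higman}}. Suppose that the kernel is the normal closure of $R$, so that $G=\langle x,y\mid R\rangle$ embeds in $\Gamma$. The elements $u_j=y^jxy^{-j}$ satisfy
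$$u_0=a^4,\qquad u_1=a^6,\qquad u_2=a^9$$
in $\Gamma$. They commute, so $R\neq1$. The exponent sum of $y$ in $R$ is zero. After conjugating, we may assume that $R$ is a cyclically reduced word in $u_0,\ldots,u_k$ which involves both $u_0$ and $u_k$. Since $x$ has infinite order, $k\geq1$.

By Magnus' proof of the Freiheitssatz \cite[Section 4.4]{MKS}, the normal closure of $x$ in $G$ is the iterated amalgam of the groups $G_j=\langle u_j,\ldots,u_{j+k}\mid y^jRy^{-j}\rangle$. Here $G_j$ and $G_{j+1}$ are amalgamated along the subgroup freely generated by $u_{j+1},\ldots,u_{j+k}$. As $u_1$ and $u_2$ commute, $k=1$. Thus $G$ contains $G_0*_{\langle u_1\rangle}G_1$. Neither $u_0\in G_0$ nor $u_2\in G_1$ is a power of $u_1$. By the normal form theorem for amalgams they do not commute, a contradiction.\hfill$\square$

\bigskip

Next we allow automorphisms. The relators of each of our presentations have normal closure $N$ in $F$, as (c) will confirm. So if two of them with the same generators are $Q^*$-equivalent, the first is $Q$-equivalent to the image of the second under an element of
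$$\Sigma=\{\phi\in\operatorname{Aut}(F):\phi(N)=N\}.$$
The group $\Sigma$ acts on the set of $Q$-classes. We claim that it fixes the standard class.

For $\X=\{x\}$, the element $\phi(x)$ has the same normal closure as $x$. It is therefore conjugate to $x^{\pm1}$ by Magnus' theorem \cite[Theorem 4.11]{MKS}. For $\X=\{x,y\}$, recall that the kernel of $\operatorname{Aut}(F)\to GL_3(\Z)$ is generated by the automorphisms which change one basis element $e$ to $fef^{-1}$ or to $e[f,g]$, where $\{e,f,g\}=\{t,x,y\}$ \cite[Theorem N4]{MKS}. The image of $\Sigma$ in $GL_3(\Z)$ is the stabilizer of the span of $x$ and $y$. So $\Sigma$ is generated by these automorphisms, by the automorphisms of $F(x,y)$, and by $t\mapsto t^{-1}$ and $t\mapsto tx$. Each generator takes the pair $(x,y)$ to a $Q$-equivalent pair. This proves the claim, and with it (a) and the first half of (b).

For the second half of (b), let $\X=\{x\}$ and let $\phi$ be given by $t\mapsto tx$, $x\mapsto x$. It fixes $x_0$ and $x_1$ and sends $x_2$ to $x_1x_2x_1^{-1}$. Hence it fixes the second relator $[x_1,c_0]$ of $\Q_n$. It sends the first to a conjugate of $x_2^{-1}x_1^{-1}c_0^nx_1$, which is congruent to $x_2^{-1}c_0^n$ modulo the second. So $\phi$ fixes the $Q$-class of $\Q_n$, as do the inner automorphisms. Since $\operatorname{Out}(F)=GL_2(\Z)$, the inner automorphisms and $\phi$ generate a subgroup of index $4$ in $\Sigma$. The orbit of the $Q$-class of $\Q_n$ therefore has at most four elements, and each $Q^*$-class contains at most four of the $\Q_n$.

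It remains to prove (c). Add to $\P$ a generator $z$ with relator $z$, and apply the automorphism $z\mapsto w^{-1}z$. Using the new relator to replace $w$ by $z$ in the other two, we reach the relators
$$yz^2y^{-1}z^{-3},\qquad x^{-1}z^4,\qquad w^{-1}z.$$
Modulo the first two, $\omega=1$ and $w=y$, so the third can be replaced by $y^{-1}z$. Now the first can be replaced by $y$, then the third by $z$, and then the second by $x$. Finally $z$ is removed.

For $\Q_n$, the same procedure with $z\mapsto c_0^{-1}z$ leads to
$$x_2^{-1}z^n,\qquad [x_1,z],\qquad c_0^{-1}z.$$
Modulo the first two relators $c_1=[x_1,x_2]$ is trivial, and so is its conjugate $c_0$. The third relator can thus be replaced by $z$, then the first by $x$ and the second by $1$. Again $z$ can be removed. Since $Q^{**}$-transformations preserve the simple homotopy type of the standard complex \cite{HM}, the proof of Theorem \ref{main} is complete.

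\bigskip

We now pass to the trivial group. For $g\in F(x,y)$, let $\P_g$ be the presentation with generators $x,y$ whose relators are obtained from those of $\P$ by substituting $g$ for $t$. In the next statement each operation (i)--(vi) counts as one transformation, however long the conjugator or the automorphism may be.

\begin{corollary}\label{trivial}
There is a constant $C$ such that every $\P_g$ can be taken to $\langle x,y\mid x,y\rangle$ by at most $C$ $Q^{**}$-transformations. There is no constant $k$ such that every $\P_g$ can be taken to $\langle x,y\mid x,y\rangle$ by at most $k$ $Q^*$-transformations.
\end{corollary}

We use two classical theorems. The first is due to Nielsen: elements $u,v$ form a basis of $F(x,y)$ if and only if $[u,v]$ is conjugate to $[x,y]^{\pm1}$ \cite[Theorem 3.9]{MKS}. The second is due to Merzlyakov \cite{Mer} (see \cite[Theorem 1.1]{Sel}). Consider a finite system of equations in variables $t,g_0,\ldots,g_k$ with coefficients in $F(x,y)$. If for every value of $t$ in $F(x,y)$ it has a solution $g_0,\ldots,g_k$ in $F(x,y)$, then it has a solution in the free group $F(t,x,y)$, with $t$ the free generator.

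\begin{proof}[Proof of Corollary \ref{trivial}]
Substituting $g$ for $t$ in the proof of Theorem \ref{main}(c) gives the first assertion.

Suppose that $k$ exists. Then at most $k$ $Q$-transformations take the relators of each $\P_g$ to a basis of $F(x,y)$. If the conjugators are regarded as unknowns $g_1,\ldots,g_k$, there are only finitely many sequences of at most $k$ $Q$-transformations. Each of them turns the relators of $\P$ into a pair of words $u,v$ in $t,x,y,g_1,\ldots,g_k$. By Nielsen's theorem, for every value of $t$ in $F(x,y)$ one of the finitely many equations
\begin{equation}\label{nielsen}
g_0[u,v]g_0^{-1}=[x,y]^{\pm1}
\end{equation}
has a solution in $F(x,y)$.

In $F(x,y)$ and in $F(t,x,y)$, the condition ``$e=1$ or $f=1$'' is equivalent to the system
$$[e,f]=[e,xfx^{-1}]=[e,yfy^{-1}]=1.$$
Indeed, centralizers of nontrivial elements of a free group are cyclic and malnormal, so a solution with $e,f\neq1$ would force $x$ and $y$ to commute. By repeating this, the disjunction of the equations \eqref{nielsen} can be written as one finite system, the same for both groups. By Merzlyakov's theorem, one of the equations \eqref{nielsen} has a solution in $F(t,x,y)$. Conjugating both relators by $g_0$, we find that $\P$ is $Q$-equivalent to a presentation $\langle t,x,y\mid u,v\rangle$ with $[u,v]=[x,y]^{\pm1}$.

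The subgroup $\langle u,v\rangle$ is free of rank two. Its intersection with the free factor $F(x,y)$ is a free factor of $\langle u,v\rangle$ which contains $[u,v]$, so it is all of $\langle u,v\rangle$. Thus $u,v\in F(x,y)$, and they form a basis of that group by Nielsen's theorem. Hence $\P$ is $Q$-equivalent to $\langle t,x,y\mid x,y\rangle$, contradicting Theorem \ref{main}(a).
\end{proof}

\bigskip

\noindent\textit{Comments.} The presentations $\Q_n$ cannot be distinguished from the standard one in a solvable test group. The first relator is congruent to $x_2^{-1}$ modulo $[N,N]$, so the quotient of $N$ by its normal closure in $F$ is perfect. In any solvable quotient of $F$, the image of $r_1$ therefore normally generates the image of $N$. There we can pass from $(r_1,r_2)$ to $(r_1,x)$ and then to $(1,x)$.

Lemmas \ref{step} and \ref{linked} imitate the valuation argument used in \cite{BM,Abr} to exhibit non-elementary matrices over Laurent polynomial rings. Closed subgroups take the place of lattices, $\partial$ moves through the Bruhat-Tits tree, and Theorem \ref{BH} replaces linear algebra. Part (c) of Theorem \ref{main} shows that the restriction to two relators is essential.

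Adding free generators to $\P$ gives, for every free group of positive rank, an aspherical presentation which is not $Q$-equivalent to the standard one. To see this, set the new generators equal to $1$. The method stops short of rank zero, because two relators which normally generate $F$ do not both lie in the kernel of a map onto $\Z$. The presentations $\P_g$ satisfy the stable Andrews-Curtis conjecture, and we do not know whether all of them satisfy the unstable one.

\end{document}
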